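\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem*{quest}{Question}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\GH}{\mathcal{GH}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
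\newcommand{\K}{\mathscr{K}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lra}{\longrightarrow}

\title{\normalsize\bf RIGIDITY IN\\ GLOBAL STABLE HOMOTOPY THEORY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the global stable homotopy category, formed with respect to all compact Lie groups, has only one stable model. The result is integral, and the model is not assumed to carry any equivariant structure. The comparison of homotopy categories need not even respect triangles or suspension: the underlying ordinary category determines the $\infty$-category of global spectra. The same holds for the family of finite groups. It also holds with coefficients in any ring spectrum with countable homotopy groups, including those whose non-equivariant module categories have exotic models.
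\end{abstract}

\section{Introduction}
\setcounter{subsection}{1}

The homotopy category of a stable homotopy theory records the homotopy groups of the mapping spectra. It does not record these spectra themselves, or the coherence of their composition. A theory is called \emph{rigid} if every stable model with the same triangulated homotopy category is nevertheless equivalent to it. The basic example is the theory of spectra. Schwede proved its rigidity first at the prime $2$ \cite{Sch01} and then integrally \cite{Sch07}. At the prime $2$, the $E(1)$-local and $K(1)$-local theories are rigid by work of Roitzheim \cite{Roi} and Ishak \cite{Ish}.

Other theories have exotic models. The homotopy category of modules over Morava $K$-theory is also the homotopy category of an algebraic theory. So is the $E(n)$-local category when $2p-2>n^2+n$, as predicted by Franke and proved in this range by Patchkoria and Pstr\k{a}gowski \cite{PP}. In algebra, derived categories of abelian categories have unique enhancements \cite{LO,Ant,CNS22}. The recent paper \cite{CNS26} compares the enhancements of the standard subcategories of a weakly approximable triangulated category.

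Patchkoria \cite{Pat} brought the subject into equivariant homotopy theory. He showed that for a finite group $G$ the $2$-local $G$-equivariant stable homotopy category has a unique \emph{equivariant} model. Here the competing model has to be enriched in $G$-spaces, with invertible representation spheres, and the equivalence has to respect orbits, restrictions, conjugations and transfers. A $v_1$-local version was obtained in \cite{PR}.

\emph{Global} homotopy theory \cite{Sch18} studies spectra on which all compact Lie groups act simultaneously and compatibly. Equivariant stable cohomotopy, $K$-theory and bordism are examples. Global spectra form a stable $\infty$-category $\Sp^{\gl}$, whose homotopy category $\GH$ is the \emph{global stable homotopy category}. This raises the following

\begin{quest} Is the global stable homotopy category rigid? \end{quest}

To our knowledge, an answer was available only for the rational theory of finite groups. That theory is the derived category of a Grothendieck category \cite[Section 4.5]{Sch18}, \cite{Wim}, so \cite{Ant} applies to it. The proofs in \cite{Sch07} and \cite{Pat} start from a comparison functor provided by a universal property. Global spectra for finite groups have a universal property too \cite{CLL}. However, it concerns a whole system of categories indexed by groups, and an abstract model of $\GH$ does not come with such a system.

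We answer the question in a stronger form than it was asked.

\begin{theo}\label{main}
Let $\C$ be a stable $\infty$-category. If $\Ho(\C)$ and $\GH$ are equivalent as ordinary categories, then $\C$ is equivalent to $\Sp^{\gl}$.
\end{theo}

\begin{coro}\label{models}
Let $\mathscr M$ be a stable model category which is either combinatorial, or simplicial, proper and cofibrantly generated in the sense of \cite{SS}. If $\Ho(\mathscr M)$ is equivalent to $\GH$, then a zigzag of Quillen equivalences connects $\mathscr M$ to orthogonal spectra with the global model structure.
\end{coro}

Theorem \ref{main} is a special case of a result with coefficients. A \emph{global family} $\F$ is a non-empty class of compact Lie groups closed under isomorphisms, closed subgroups and quotients. We write $\Sp^{\F}$ for the associated global theory. A stable $\infty$-category is \emph{countable} if its homotopy category has countably many isomorphism classes and countable morphism groups. The superscript $\omega$ denotes compact objects.

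\begin{theo}\label{general}
Let $\F$ be a global family which is closed under products with finite groups. Let $\D$ be a compactly generated stable $\infty$-category with $\D^\omega$ countable, and put $\G=\Sp^{\F}\otimes\D$.

{\rm (i)} For any stable $\infty$-category $\LL$, every equivalence of categories $\Ho(\G^\omega)\to\Ho(\LL)$ is isomorphic to one induced by an equivalence $\G^\omega\to\LL$. The latter is unique up to natural equivalence.

{\rm (ii)} For any stable $\infty$-category $\C$ and any equivalence of categories $\Psi\colon\Ho(\G)\to\Ho(\C)$, there is an equivalence $\G\to\C$ which agrees with $\Psi$ on the homotopy category of compact objects, up to natural isomorphism.
\end{theo}

For instance, $\F$ may consist of all finite groups or of all compact Lie groups, and $\D$ may be the category of modules over a ring spectrum with countable homotopy groups. Thus the $p$-local and the rational global theories are rigid. The exotic models recalled above have no global counterparts:

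\begin{coro}\label{nonalg}
Let $\F$ be as in Theorem \ref{general}, let $p$ be any prime and let $n\geq1$. If $\D$ is the category of $K(n)$-modules or of $E(n)$-local spectra, then $\Ho(\Sp^{\F}\otimes\D)$ is not equivalent to the homotopy category of a pretriangulated dg category.
\end{coro}

The proof shares an ingredient with the induction step of \cite[Section 7.3]{Pat}. There an endofunctor, about which little is known, is composed with inflation on one side and with geometric fixed points on the other. Since geometric fixed points undo inflation, the result is an endofunctor of the simpler category of free spectra for a Weyl group.

We treat an abstract equivalence $\Psi$ in a similar way, but we inflate to auxiliary groups that have nothing to do with the objects at hand. Let $\Gamma_S$ be a product of large finite simple groups, indexed by a finite set $S$. By a theorem of Dress, geometric $\Gamma_S$-fixed points are then an integral direct summand of the genuine fixed points, and so they are visible in the homotopy category. As $S$ varies, the inflation maps between these geometric fixed points form a cube. It turns out that every coherent cube of compact global spectra arises in this way from a \emph{single} global spectrum. We can apply $\Psi$ to this one object and read off a coherent cube in the other model. Such diagrams are enough to construct a functor.

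The argument thus has a categorical part and an equivariant part. The first is a relative of the results of Renaudin \cite{Ren} and Arlin \cite{Arl}, which recover a homotopy theory from the homotopy categories of its diagram categories. In our situation those categories are not given, and we have to find them inside the homotopy category. The second part uses Dress's idempotents \cite{Dre}, whose relation to geometric fixed points goes back to Araki \cite{Ara}. It is an integral shadow of the description of rational global spectra for finite groups by geometric fixed points and inflations \cite{Sch18,Wim}.

No information about the stable stems is needed, apart from their countability. On the other hand, the method needs large simple groups. It says nothing about the family of abelian groups, and it does not reprove Schwede's theorem, which is the case of the trivial family.

Section \ref{prel} collects background material. In Section \ref{cat} we introduce self-similar stable $\infty$-categories and prove that the countable ones are determined by their homotopy categories. Section \ref{simple} constructs global spectra $Q_S$ from simple groups, and Section \ref{maps} computes the relevant maps between them. The proofs of the results above are completed in Section \ref{final}.

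\section{Preliminaries}\label{prel}

\subsection{Stable $\infty$-categories}\label{stable}

Our references are \cite{HTT,HA}. We write $\Map$ for mapping spaces, $\map$ for mapping spectra and $[-,-]$ for morphisms in the homotopy category. Thick subcategories are full and closed under equivalences. We use the following standard facts.

An exact functor of stable $\infty$-categories is an equivalence if it is one on homotopy categories. A stable $\infty$-category is idempotent complete if its homotopy category is \cite[1.2.4.6]{HA}. If $\C$ is stable and $\Ho(\C)$ has small coproducts and a set of compact generators, then $\C\simeq\Ind(\C^\omega)$, and compactness can be tested on coproducts in $\Ho(\C)$ \cite[1.4.4]{HA}. A countable stable $\infty$-category is equivalent to a quasi-category with countably many simplices \cite[5.4.1.2]{HTT}.

The tensor product of two compactly generated stable $\infty$-categories is compactly generated by the objects $X\otimes d$ with $X$ and $d$ compact. For such objects,
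\begin{equation}\label{kunneth}
\map(X\otimes d,Y\otimes d')\simeq\map(X,Y)\otimes\map(d,d').
\end{equation}

\subsection{Global spectra}\label{global}

The $\infty$-category $\Sp^{\gl}$ is obtained from orthogonal spectra by inverting the maps that induce isomorphisms on $\pi_*^G$ for all compact Lie groups $G$. Inverting the maps that do so for $G\in\F$ gives $\Sp^{\F}$.

The global classifying space of $G$ is the orthogonal space $B_G(W)=\mathbf L(V,W)/G$. Here $V$ is a faithful $G$-representation and $\mathbf L$ denotes linear isometric embeddings. Put $b(G)=\Sigma^\infty_+B_G$, and let $\U_K$ denote a complete $K$-universe. The following facts are from \cite[Sections 1.1, 1.3, 1.5, 3.3, 4.1 and 4.3--4.5]{Sch18}; see \cite{LNP} for an $\infty$-categorical treatment.

\medskip
(G1) The objects $b(G)$ are compact generators. Evaluation at a tautological class $u_G\in\pi_0^G(b(G))$ gives isomorphisms $[\Sigma^kb(G),X]\cong\pi_k^G(X)$. A homomorphism $\alpha\colon K\to G$ induces the map $b(K)\to b(G)$ that classifies $\alpha^*u_G$.

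(G2) The smash product $\otimes$ makes $\Sp^{\gl}$ presentably symmetric monoidal, with unit $\Sph=b(e)$. The external product $u_G\times u_K$ classifies an equivalence $b(G\times K)\simeq b(G)\otimes b(K)$.

(G3) A global spectrum $X$ has an underlying genuine $K$-spectrum $U_KX$, with the same $K$-equivariant homotopy groups. The functors $U_K$ are exact, symmetric monoidal and compatible with restriction to subgroups. We write $\Phi^KX$ for the geometric fixed points $\Phi^KU_KX$.

(G4) We have $U_Kb(G)\simeq\Sigma^\infty_+B_G(\U_K)$. Under this equivalence the maps $b(G)\to b(G)\otimes b(G)$ and $b(G)\to\Sph$, induced by $G\to G\times G$ and $G\to e$, come from the diagonal of the space $B_G(\U_K)$ and from its map to a point. Moreover,
$$B_G(\U_K)^K\simeq\coprod_{[\alpha\colon K\to G]}BC_G(\alpha),$$
where the union is over conjugacy classes of continuous homomorphisms and $C_G(\alpha)$ is the centralizer of the image. The image of $\alpha^*u_G$ in $\pi_0\Phi^Kb(G)$ is the class of the component of $\alpha$.

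(G5) The left adjoint of $\Sp^{\gl}\to\Sp^{\F}$ identifies $\Sp^{\F}$ with the localizing subcategory generated by the $b(G)$ with $G\in\F$.
\medskip

There are countably many isomorphism classes of compact Lie groups. Each group $\pi_k^K(b(G))$ is a sequential colimit of sets of equivariant homotopy classes of maps between finite $K$-CW complexes, so it is countable. Hence $(\Sp^{\F})^\omega$ is countable.

\subsection{Geometric fixed points and inflation}\label{geo}

Let $L$ be a compact Lie group. The functors $\Phi^K$, for closed $K\leq L$, are symmetric monoidal, satisfy $\Phi^K\Sigma^\infty A\simeq\Sigma^\infty A^K$, and jointly detect the zero object among $L$-spectra.

For a closed normal subgroup $\Gamma$ of $L$, let $E[\Gamma]$ be the universal space for the family of subgroups that do not contain $\Gamma$. Let $\widetilde E[\Gamma]$ be the cofiber of $E[\Gamma]_+\to S^0$. For every based $L$-CW complex $A$, the composite
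\begin{equation}\label{inflation}
\pi_*^{L/\Gamma}(\Sigma^\infty A^\Gamma)\lra\pi_*^L(\Sigma^\infty A)\lra\pi_*^L(\widetilde E[\Gamma]\wedge\Sigma^\infty A)
\end{equation}
is an isomorphism \cite[II.9]{LMS}. The first map is inflation followed by the inclusion $A^\Gamma\subset A$. This is the form in which we use that geometric fixed points undo inflation; compare \cite[Section 6.1]{Pat}.

\subsection{Presentations by posets}

Every $\infty$-category is a localization of a poset \cite{BK}, \cite[Section 6.3.7]{Ker}. We need a version with control on sizes, and we include a proof.

Let $0\leq m\leq\infty$, and let $[m]$ be $\{0,\dots,m\}$, or $\mathbb N$ if $m=\infty$. For a simplicial set $K$, let $I_m(K)$ be the poset of pairs $(S,\sigma)$, where $S\subset[m]$ is finite and non-empty and $\sigma\colon\Delta^S\to K$ is a simplex. We put $(S,\sigma)\leq(T,\tau)$ if $S\subset T$ and $\tau$ restricts to $\sigma$. Taking last vertices gives a natural map of simplicial sets $\lambda\colon I_m(K)\to K$.

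Let $W$ be the set of relations $(S,\sigma)\leq(T,\tau)$ of the following two types:

(a) $\max S=\max T$;

(b) $S=\{a\}$ and $T=\{a,b\}$ with $a<b$, and $\tau$ is a degenerate edge.

\noindent The map $\lambda$ sends these relations to degenerate edges. The poset $I_\infty(K)$ is countable if $K$ is. The poset $I_m(K)$ is finite if $m$ and $K$ are finite.

\begin{lem}\label{poset}
Let $\dim K\leq m$ and let $\E$ be an $\infty$-category. Then $\lambda^*$ is an equivalence from $\Fun(K,\E)$ to the full subcategory of those functors $I_m(K)\to\E$ that invert $W$.
\end{lem}

\begin{proof}
The set of $k$-simplices of the nerve of $I_m(K)$ is the disjoint union of the sets $K_{|S_k|-1}$ over all chains $S_0\subset\dots\subset S_k$. So this nerve, together with its set of edges $W$, preserves colimits and monomorphisms as a functor of $K$. Both sides of the assertion therefore turn coproducts, pushouts along monomorphisms and increasing unions into homotopy limits. By induction over skeleta we may assume $K=\Delta^n$ with $n\leq m$.

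Let $O$ be the set $[m]\times[n]$, ordered by $(a,i)<(b,j)$ if $a<b$ and $i\leq j$. Then $I_m(\Delta^n)$ is the poset of non-empty finite chains in $O$. The map $\max\colon I_m(\Delta^n)\to O$ is the localization at the relations of type (a). Indeed, the same induction, now over the simplices of the nerve of $O$, reduces this claim to the poset of non-empty subsets of some $[k]$. There $\max$ has the fully faithful right adjoint $i\mapsto\{0,\dots,i\}$, and the unit is of type (a).

The relations of type (b) map onto the relations $(a,i)<(b,i)$, which we call vertical. It remains to see that the projection $\pi\colon O\to[n]$ is the localization at the vertical relations. It has the monotone section $s(i)=(i,i)$. The map $w(a,i)=(\max(a,i),i)$ is monotone as well, and $\mathrm{id}\leq w\geq s\pi$ by relations that are vertical or identities. Hence $s^*$ is inverse to $\pi^*$ on the functors that invert the vertical relations.
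\end{proof}

\section{Categorical input}\label{cat}

\subsection{Outline}

For a set $N$, let $P(N)$ be the poset of finite subsets of $N$.

\begin{defi}\label{frame}
Let $\K$ be a stable $\infty$-category and $\A$ a thick subcategory. An \emph{$N$-frame} on $\A$ consists of thick subcategories $\A_S\subset\K$ for $S\in P(N)$, with $\A_\emptyset=\A$, such that the following hold.

(F1) If $S\not\subset T$, then $[A,B]=0$ for all $A\in\A_T$ and $B\in\A_S$.

(F2) For every $X\in\A$ and every $S$ there is a morphism $\ve\colon X_S\to X$, with $X_S\in\A_S$, such that $\ve_*\colon[A,X_S]\to[A,X]$ is bijective whenever $A\in\A_T$ and $S\subset T$.

(F3) The map $\ve^*\colon[X,Y]\to[X_S,Y]$ is bijective for all $X,Y\in\A$, and every object of $\A_S$ is isomorphic to some $X_S$.
\end{defi}

The morphism in (F2) is unique up to unique isomorphism over $X$ in $\Ho(\K)$. Since all the subcategories are closed under shifts, the bijections in (F2) and (F3) come from equivalences of mapping spectra.

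The example to keep in mind is $\K=\Fun(P(N),\A)$, with $\A$ embedded as the constant diagrams. Here $X_S$ is the free diagram $S_!X$, whose value at $T$ is $X$ if $S\subset T$ and $0$ otherwise.

\begin{defi}\label{selfsim}
A stable $\infty$-category $\K$ is \emph{self-similar} if it is idempotent complete and admits
thick subcategories $\A^1\subset\A^2\subset\cdots$ with union $\K$, infinite sets $N^1\supset N^2\supset\cdots$, and an $N^n$-frame $(\A^n_S)$ on each $\A^n$, with the following property.

(F4) For $m\leq n$ and $S\in P(N^n)$, the subcategory $\A^m_S$ consists of the objects $X_S$, formed in the $n$-th frame, with $X\in\A^m$.
\end{defi}

By (F4), for $X\in\A^m$ the morphism $X_S\to X$ is the same in both frames. We call $n$ the \emph{level} of the $n$-th frame.

\begin{theo}\label{reduction}
Let $\K$ be a countable self-similar stable $\infty$-category, let $\LL$ be a stable $\infty$-category, and let $\Psi\colon\Ho(\K)\to\Ho(\LL)$ be an equivalence of categories. Then there is an equivalence $F\colon\K\to\LL$ with $\Ho(F)\cong\Psi$, and $F$ is unique up to natural equivalence.
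\end{theo}

This reduces Theorem \ref{general} to showing that compact global spectra are self-similar, which is the subject of the later sections. For the rest of this section we fix $\K$, $\LL$ and $\Psi$ as in the theorem. Note that $\Psi$ is additive and that $\LL$ is idempotent complete.

We first show that $\Psi$ carries frames to frames. Next we use a frame to turn objects into coherent diagrams. This allows us to move finite diagrams from $\K$ to $\LL$, and Lemma \ref{poset} then produces $F$.

\subsection{Recovering the suspension}

That the suspension is reflected in iterated weak cokernels is an observation of Heller \cite{Hel}. We need the following elementary form of it. A \emph{weak cokernel} of $f$ is a morphism $g$ with $gf=0$ through which every morphism annihilating $f$ factors.

\begin{lem}\label{cones}
In a triangulated category, let $g\colon B\to C$ be a weak cokernel of $f\colon A\to B$.

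{\rm (i)} The cone of $f$ is a retract of $C\oplus\Sigma A$.

{\rm (ii)} Suppose that $0$ is the only endomorphism $x$ of $A$ with $fx=0$, and the only endomorphism $y$ of $C$ with $yg=0$. Then $A\to B\to C$ extends to a distinguished triangle.
\end{lem}

\begin{proof}
Choose a distinguished triangle $A\xrightarrow{f}B\xrightarrow{h}Z\xrightarrow{\partial}\Sigma A$. There are morphisms $a\colon Z\to C$ and $b\colon C\to Z$ with $ah=g$ and $bg=h$. Since $(1-ba)h=0$, we have $1-ba=v\partial$ for some $v\colon\Sigma A\to Z$. This proves (i).

In (ii), the equation $(1-ab)g=0$ gives $ab=1$, so $v\partial$ is idempotent. The equation $(\Sigma f)\partial v=0$ gives $\partial v=0$. Hence $v\partial=v\partial v\partial=0$, and $a$ is an isomorphism.
\end{proof}

\begin{prop}\label{transfer}
We have $\Psi\Sigma X\cong\Sigma\Psi X$ for every object $X$ of $\K$. The functor $\Psi$ induces a bijection on thick subcategories, and the subcategories $\Psi(\A^n_S)$ make $\LL$ self-similar.
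\end{prop}

\begin{proof}
Let $X\in\A^n$, choose a non-empty $S\in P(N^n)$, and form the rotated distinguished triangle
$$X_S\xrightarrow{\ \ve\ }X\lra Z\lra\Sigma X_S\lra\Sigma X\lra\Sigma Z.$$
We have $[X,X_S]=0$ by (F1) and $[Z,X]=0$ by (F3). It follows that both sequences
$$X\to Z\to\Sigma X_S\qquad\text{and}\qquad Z\to\Sigma X_S\to\Sigma X$$
satisfy the hypotheses of Lemma \ref{cones}(ii). In the first, the endomorphisms $x$ and $y$ in question factor through morphisms $X\to X_S$ and $\Sigma X\to\Sigma X_S$. In the second, they factor through morphisms $Z\to X$ and $\Sigma Z\to\Sigma X$.

These hypotheses refer only to the additive category. So the images of both sequences under $\Psi$ extend to distinguished triangles in $\Ho(\LL)$. The first triangle shows that the cone of $\Psi Z\to\Psi\Sigma X_S$ is $\Sigma\Psi X$. The second shows that it is $\Psi\Sigma X$.

The image of a thick subcategory under $\Psi$ or its inverse is therefore closed under shifts, finite sums and retracts. By Lemma \ref{cones}(i) it is also closed under cones. Finally, conditions (F1)--(F4) refer only to the underlying ordinary category.
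\end{proof}

We decorate the frames of $\LL$, and everything constructed from them, with a prime.

\subsection{From objects to diagrams}

Fix a level, drop it from the notation, and put $P=P(N)$. For $I\subset P$, let $\B_I$ be the thick subcategory generated by the $\A_S$ with $S\in I$. Put $\B=\B_P$. Subsets of $P$ always carry the induced order.

\begin{prop}\label{decode}
The assignment $(S,X)\mapsto X_S$ extends to a functor $P^{\op}\times\A\to\K$. There is an exact functor $R\colon\B\to\Fun(P,\A)$ with natural equivalences
$$\map(X,RZ(S))\simeq\map(X_S,Z),$$
and it has the following properties.

{\rm (i)} $R(Y_S)\simeq S_!Y$ for $Y\in\A$.

{\rm (ii)} For $I\subset P$, $Z_0\in\B_I$ and $Z\in\B$, the map $\Map(Z_0,Z)\to\Map(RZ_0|_I,RZ|_I)$ is an equivalence.

{\rm (iii)} For finite $I\subset P$, the functor $Z\mapsto RZ|_I$ is an equivalence $\B_I\to\Fun(I,\A)$.
\end{prop}

\begin{proof}
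Let $\E$ be the full subcategory of $P^{\op}\times\Fun(\Delta^1,\K)$ on the pairs $(S,\ve\colon X_S\to X)$ as in (F2). The functor $\E\to P^{\op}\times\A$ that remembers $S$ and $X$ is essentially surjective. It is also fully faithful. Indeed, for $S\subset T$ and $f\colon Y\to X$, the space of commutative squares from $Y_T\to Y$ to $X_S\to X$ that extend $f$ is a fiber of $\Map(Y_T,X_S)\to\Map(Y_T,X)$. This fiber is contractible by (F2). Inverting the equivalence and taking sources of arrows gives the first assertion.

For fixed $S$ the functor $X\mapsto X_S$ is exact, because $\Map(A,X_S)\simeq\Map(A,X)$ for $A\in\A_S$. For $Y\in\A$, conditions (F1)--(F3) give
\begin{equation}\label{hom}
\map(X_T,Y_S)\simeq\map(X_T,Y)\simeq\map(X,Y)\quad\text{if }S\subset T,
\end{equation}
and $\map(X_T,Y_S)=0$ otherwise. So the functor $X\mapsto\map(X_T,Z)$ on $\A$ is representable when $Z=Y_S$. Since $\A$ is idempotent complete, it is representable for all $Z\in\B$. The Yoneda lemma now yields $R$.

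The identity of $Y_S$ gives a morphism $Y\to R(Y_S)(S)$, and hence a morphism $S_!Y\to R(Y_S)$. By the computation just made, this is an equivalence, which proves (i).

It suffices to prove (ii), for mapping spectra, when $Z_0=Y_S$ with $S\in I$. By (i), the map is then the defining equivalence $\map(Y_S,Z)\simeq\map(Y,RZ(S))$.

For finite $I$, the free diagrams $S_!Y$ with $S\in I$ generate $\Fun(I,\A)$ as a stable subcategory, by induction on the size of $I$. So (iii) follows from (i) and (ii).
\end{proof}

By Proposition \ref{transfer} we have $\Psi(\B_I)=\B'_I$, and there is a corresponding functor $R'$ for $\LL$. For $X\in\A$ and $Z\in\B$, consider the bijections
$$[\Psi X,R'\Psi Z(S)]\cong[(\Psi X)_S,\Psi Z]\cong[\Psi(X_S),\Psi Z]\cong[X,RZ(S)]\cong[\Psi X,\Psi(RZ(S))].$$
The second one uses the unique isomorphism $(\Psi X)_S\cong\Psi(X_S)$ over $\Psi X$. In the homotopy category, the morphism $Y_T\to X_S$ induced by $S\subset T$ and $Y\to X$ is the unique one compatible with the maps $\ve$. Hence the bijections are natural in $X$, $S$ and $Z$. They define an isomorphism
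\begin{equation}\label{theta}
\theta_Z\colon R'\Psi Z\cong\Psi\circ RZ
\end{equation}
of functors $P\to\Ho(\LL)$, natural in $Z\in\Ho(\B)$. In other words, $R'\Psi Z$ is a coherent diagram in $\LL$ whose underlying incoherent diagram is the image of $RZ$.

\subsection{Lifting finite diagrams}

Let $I$ be a poset and $D\colon I\to\K$ a diagram. A \emph{lift} of $D$ is a diagram $D'\colon I\to\LL$ together with an isomorphism $\theta\colon D'\cong\Psi\circ D$ of functors $I\to\Ho(\LL)$. Two lifts are \emph{equivalent} if there is a natural equivalence between them that is compatible with the isomorphisms $\theta$.

Now let $I$ be finite. A \emph{placement} of $D$ is a level $n$ such that $D$ takes values in $\A^n$, together with an order embedding $\iota\colon I\to P(N^n)$ with non-empty values. The elements of the sets $\iota(i)$ are its \emph{labels}. Placements exist, and their labels can be chosen outside any given finite set: take an injection $\ell\colon I\to N^n$ and put $\iota(i)=\{\ell(j)\mid j\leq i\}$.

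Given a placement, regard $I$ as a subset of $P(N^n)$. By Proposition \ref{decode}(iii) there are an object $Z\in\B^n$ and an equivalence $a\colon RZ|_I\simeq D$. Then $R'\Psi Z|_I$, together with $\Psi(a)\circ\theta_Z$, is a lift of $D$. We denote it by $L(D;n,\iota)$.

\begin{lem}\label{restrict}
Up to equivalence of lifts, the following hold.

{\rm (i)} The lift $L(D;n,\iota)$ does not depend on the choice of $Z$ and $a$.

{\rm (ii)} For $J\subset I$ we have $L(D;n,\iota)|_J\simeq L(D|_J;n,\iota|_J)$.

{\rm (iii)} If $m\leq n$ and $D$ takes values in $\A^m$, then $L(D;n,\iota)\simeq L(D;m,\iota)$.
\end{lem}

\begin{proof}
Fix one choice $(Z_0,a_0)$ with $Z_0\in\B^n_I$. For any other choice $(Z,a)$, Proposition \ref{decode}(ii) gives a morphism $Z_0\to Z$ that induces $a^{-1}a_0$. Applying $\Psi$ and $R'$ gives a natural transformation between the two lifts. It is compatible with the isomorphisms $\theta$, because \eqref{theta} is natural in $Z$. In particular it is an objectwise equivalence. This proves (i). Part (ii) follows, since the same $Z$ can be used for $I$ and for $J$.

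For (iii), choose $Z\in\B^m_I\subset\B^n_I$. By (F4), the functors $(S,X)\mapsto X_S$ of the two levels agree on $P(N^n)^{\op}\times\A^m$. By Proposition \ref{decode}(i), the diagram $RZ|_I$ formed at level $n$ takes values in $\A^m$. It therefore represents the same functor as the diagram formed at level $m$. The same holds for $\Psi Z$, and the two isomorphisms \eqref{theta} are defined by the same bijections for $X\in\A^m$.
\end{proof}

\begin{prop}\label{natural}
Let $g\colon J\to I$ be a monotone map of finite posets and let $D\colon I\to\K$ be a diagram. For all placements $(n,\iota)$ of $D$ and $(m,\kappa)$ of $Dg$, the lifts $L(D;n,\iota)\circ g$ and $L(Dg;m,\kappa)$ are equivalent.
\end{prop}

\begin{proof}
Suppose first that $m=n$ and that $\iota$ and $\kappa$ have no label in common. Put $\mu(j)=\iota(g(j))\cup\kappa(j)$ and
$$M=\iota(I)\sqcup\kappa(J)\sqcup\mu(J)\subset P(N^n).$$
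Define $r\colon M\to I$ by $r\iota=\mathrm{id}$ and $r\kappa=r\mu=g$. The only relations between different parts of $M$ are $\iota(i)\subset\mu(j)$ for $i\leq g(j)$, and $\kappa(j')\subset\mu(j)$ for $j'\leq j$. So $r$ is monotone.

Let $D'$ be the lift of $Dr$ for the tautological placement of $M$. The inequalities $\iota g\leq\mu\geq\kappa$ give natural transformations
$$D'\iota g\lra D'\mu\longleftarrow D'\kappa.$$
Under $\theta$, both become the identity of $\Psi\circ Dg$. So they are equivalences of lifts. By Lemma \ref{restrict}(ii), the outer terms are the two lifts in the statement.

In general, choose a placement $\nu$ of $Dg$ at level $\max(m,n)$ that shares no label with $\iota$ or $\kappa$. The first case and Lemma \ref{restrict}(iii) give
\[L(D;n,\iota)\circ g\simeq L(Dg;n,\nu)\simeq L(Dg;m,\nu)\simeq L(Dg;m,\kappa).\qedhere\]
\end{proof}

Taking $g=\mathrm{id}$ shows that the lift does not depend on the placement. From now on we write $L(D)$.

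\begin{lem}\label{squares}
If $D\colon[1]\times[1]\to\K$ is a cocartesian square, then so is $L(D)$.
\end{lem}

\begin{proof}
Place the square as $I\subset P(N^n)$, and let $J\subset I$ be the complement of its last vertex. For $S\in J$, the free square $S_!Y|_I$ is cocartesian. Hence $RZ|_I$ is cocartesian for every $Z\in\B_J$, and likewise in $\LL$.

Choose $Z\in\B_J$ with $RZ|_J\simeq D|_J$. Then $RZ|_I\simeq D$, because both squares are cocartesian. Thus $L(D)\simeq R'\Psi Z|_I$, and $\Psi Z$ lies in $\B'_J$.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}

We may assume that $\K$ has countably many simplices. Put $I=I_\infty(\K)$, with its map $\lambda\colon I\to\K$. Write the countable poset $I$ as an increasing union of finite subposets $J_1\subset J_2\subset\cdots$.

\medskip
\noindent\emph{Existence.} By Proposition \ref{natural}, the lift $L(\lambda|_{J_{k+1}})$ restricts on $J_k$ to a lift equivalent to $L(\lambda|_{J_k})$. The restriction functor $\Fun(J_{k+1},\LL)\to\Fun(J_k,\LL)$ is an isofibration. So we can inductively replace these lifts by equivalent ones that extend each other strictly, including their isomorphisms $\theta$. Their union is a lift $D'\colon I\to\LL$ of $\lambda$.

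Since $\Psi\circ\lambda$ inverts $W$, so does $D'$. By Lemma \ref{poset} there is a functor $F\colon\K\to\LL$ with $F\lambda\simeq D'$. The same lemma, applied with $\E=\Ho(\LL)$, shows that $\theta$ descends to an isomorphism $\Ho(F)\cong\Psi$. In particular, $F$ preserves zero objects.

Let $\sigma\colon\square=\Delta^1\times\Delta^1\to\K$ be a cocartesian square. It induces a monotone map $g$ from the finite poset $I_2(\square)$ to $I$. We have $\lambda g=\sigma\lambda_\square$, where $\lambda_\square\colon I_2(\square)\to[1]\times[1]$ is the last vertex map. Since $g$ lands in some $J_k$, Proposition \ref{natural} gives
$$F\sigma\lambda_\square\simeq D'g\simeq L(\lambda g)=L(\sigma\lambda_\square)\simeq L(\sigma)\lambda_\square.$$
By Lemma \ref{poset} we get $F\sigma\simeq L(\sigma)$, and this square is cocartesian by Lemma \ref{squares}. So $F$ is exact. It is an equivalence on homotopy categories, and therefore an equivalence.

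\medskip
\noindent\emph{Uniqueness.} Let $F_1,F_2\colon\K\to\LL$ be equivalences and let $\varphi\colon\Ho(F_1)\cong\Ho(F_2)$. Both functors carry the frames of $\K$ to the same frames of $\LL$. The functor $R$ was constructed from a frame by universal properties. So there are canonical equivalences $F_jR\simeq R'F_j$, compatible with change of level. Hence $R'(\varphi_Z)$ defines an isomorphism $F_1RZ\to F_2RZ$ in $\Ho(\Fun(P,\LL))$, natural in $Z\in\Ho(\B)$.

For a placed diagram $D$ with a choice $(Z,a)$, this restricts to a homotopy class of natural equivalences $\eta_D\colon F_1D\to F_2D$. Naturality along the morphism $Z_0\to Z$ in the proof of Lemma \ref{restrict} shows that $\eta_D$ does not depend on $(Z,a)$. As in that lemma, it is then compatible with restriction and with change of level.

In the proof of Proposition \ref{natural}, the diagram $Dr$ sends the transformations $\iota g\leq\mu\geq\kappa$ to identities. So the restrictions of $\eta_{Dr}$ along $\iota g$, $\mu$ and $\kappa$ are homotopic. It follows, by the same two steps as there, that $\eta_{Dg}=\eta_D\,g$ for all placements.

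Thus the classes $\eta_{\lambda|_{J_k}}$ are compatible with each other. Restriction induces Kan fibrations on spaces of natural transformations, so we can choose representatives that extend each other. This gives $F_1\lambda\simeq F_2\lambda$, and $F_1\simeq F_2$ by Lemma \ref{poset}. \qed

\section{Global spectra associated with simple groups}\label{simple}

\subsection{The auxiliary groups}

For $i\geq3$, let $\Gamma_i$ be the symplectic group of a $2i$-dimensional vector space over $\mathbb F_2$. It is a non-abelian simple group, all of whose automorphisms are inner \cite[Chapters 11 and 12]{Car}, and its order increases with $i$. These are the only properties we use. For a finite set $T$ of indices, put $\Gamma_T=\prod_{i\in T}\Gamma_i$.

A finite group is \emph{involved} in a compact Lie group $G$ if it is a quotient of a closed subgroup of $G$. We say that $G$ \emph{avoids} a set of indices if none of the corresponding groups $\Gamma_i$ is involved in $G$.

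\begin{lem}\label{groups}
Let $G$ be a compact Lie group and $T$ a finite set of indices.

{\rm (i)} Only finitely many $\Gamma_i$ are involved in $G$.

{\rm (ii)} Suppose that $G$ avoids $T$. Then a closed subgroup $K\leq G\times\Gamma_T$ which projects onto $\Gamma_i$ for all $i\in T$ contains $\Gamma_T$.

{\rm (iii)} Suppose that $G$ avoids $\{i\}$, and let $H\leq G$ be closed. The number of closed normal subgroups of $H\times\Gamma_T$ with quotient isomorphic to $\Gamma_i$ is $1$ if $i\in T$, and $0$ otherwise.
\end{lem}

\begin{proof}
(i) Embed $G$ in $U(n)$, and let $H\to\Gamma_i$ be a surjection from a closed subgroup. The group $H$ has a finite subgroup that meets all its components \cite[Lemme 5.11 and its footnote]{BS}. This subgroup also surjects onto $\Gamma_i$. By Jordan's theorem it has an abelian normal subgroup whose index is bounded in terms of $n$. That normal subgroup maps trivially to $\Gamma_i$, so $|\Gamma_i|$ is bounded.

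(ii) Otherwise, let $i\in T$ be maximal with $\Gamma_i\not\subset K$. The intersection $K\cap\Gamma_i$ is normal in $\Gamma_i$, hence trivial. We have $K=K'\times\prod_{j>i}\Gamma_j$ with $K'\leq G\times\prod_{j\leq i}\Gamma_j$. The group $K'$ surjects onto $\Gamma_i$ and embeds in $G\times\prod_{j<i}\Gamma_j$. A simple group involved in a product is involved in one of the factors. This is impossible here, since $G$ avoids $T$ and $|\Gamma_j|<|\Gamma_i|$ for $j<i$.

(iii) Under a surjection onto $\Gamma_i$, the factors of $H\times\Gamma_T$ map to commuting normal subgroups. So exactly one factor surjects, and the others map trivially. That factor can only be $\Gamma_i$.
\end{proof}

\subsection{The summands $Q_i$}

Dress's theorem \cite{Dre} says that for every perfect subgroup $J$ of a finite group, the integral Burnside ring contains an idempotent with the following marks. The mark at $H$ is $1$ if the last term of the derived series of $H$ is conjugate to $J$, and it is $0$ otherwise. Since $\Gamma_i$ is perfect, we obtain an idempotent
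$$e_i\in\pi_0^{\Gamma_i}(\Sph)$$
whose degree on geometric $H$-fixed points is $1$ for $H=\Gamma_i$ and $0$ for all proper subgroups $H$.

By (G1) we may regard $e_i$ as a morphism $b(\Gamma_i)\to\Sph$. The composite
$$\hat e_i\colon b(\Gamma_i)\xrightarrow{\ \mathrm{diag}\ }b(\Gamma_i)\otimes b(\Gamma_i)\xrightarrow{\ e_i\otimes1\ }b(\Gamma_i)$$
classifies $e_i\cdot u_{\Gamma_i}$. It therefore represents multiplication by $e_i$ on $\pi_0^{\Gamma_i}$, and it is idempotent. Let $Q_i$ be its image. This is a compact global spectrum, with a morphism
$$\ve\colon Q_i\lra b(\Gamma_i)\lra b(e)=\Sph.$$

\begin{prop}\label{phiQ}
Let $K$ be a compact Lie group, and let $c$ be the number of its closed normal subgroups with quotient isomorphic to $\Gamma_i$. If $c=0$, then $\Phi^KQ_i=0$. If $c=1$, then $\Phi^K(\ve)\colon\Phi^KQ_i\to\Sph$ is an equivalence.
\end{prop}

\begin{proof}
By (G4) we have $\Phi^Kb(\Gamma_i)\simeq\Sigma^\infty_+M$, where $M=\coprod_{[\alpha]}BC_{\Gamma_i}(\alpha)$. The map $\Phi^K(e_i)\colon\Sigma^\infty_+M\to\Sph$ determines a class in $H^0(M;\mathbb Z)$. Its value on the component of $\alpha$ is the degree of $\alpha^*e_i$ on geometric $K$-fixed points. This degree is $1$ if $\alpha$ is surjective and $0$ otherwise.

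On integral homology, $\Phi^K(\hat e_i)$ is the cap product with this class. So it is the projection to the components of the surjective homomorphisms. These components are contractible, since $\Gamma_i$ has trivial center. There are $c$ of them, since $\Gamma_i$ has no outer automorphisms.

Hence the homology of $\Phi^KQ_i$ is $\mathbb Z^c$, concentrated in degree $0$, and $\ve$ induces the sum map $\mathbb Z^c\to\mathbb Z$. The spectrum $\Phi^KQ_i$ is connective, being a retract of a suspension spectrum. The Hurewicz theorem finishes the proof.
\end{proof}

For a finite set $S$ of indices, put $Q_S=\bigotimes_{i\in S}Q_i$, and let $\ve\colon Q_S\to\Sph$ be the product of the maps above. By (G2), the object $Q_S\otimes b(G)$ is a retract of $b(G\times\Gamma_S)$.

\section{A computation of morphism groups}\label{maps}

\subsection{Maps out of $Q_T\otimes b(G)$}

Let $T$ be a finite set of indices and let $G$ be a compact Lie group that avoids $T$. Put $L=G\times\Gamma_T$ and $\widetilde E=\widetilde E[\Gamma_T]$, and let $q\colon L\to G$ be the projection.

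\begin{lem}\label{corep}
For every global spectrum $Z$ there is a natural isomorphism
$$[\Sigma^kQ_T\otimes b(G),Z]\cong\pi_k^L(\widetilde E\wedge U_LZ).$$
It identifies precomposition with $\ve\otimes1\colon Q_T\otimes b(G)\to b(G)$ with the composite
$$\pi_k^G(Z)\xrightarrow{\ q^*\ }\pi_k^L(Z)\lra\pi_k^L(\widetilde E\wedge U_LZ).$$
In particular, $\map(Q_T\otimes b(G),Z)=0$ if $\Phi^{H\times\Gamma_T}Z=0$ for all closed $H\leq G$.
\end{lem}

\begin{proof}
Let $e_T\in\pi_0^L(\Sph)$ be the product of the inflations of the $e_i$, for $i\in T$. By (G1) and (G2), the left hand side is the summand $e_T\cdot\pi_k^L(Z)$, and precomposition with $\ve\otimes1$ is $x\mapsto e_T\cdot q^*x$.

The degree of $e_T$ on geometric $K$-fixed points is $1$ if $K$ projects onto each $\Gamma_i$, and $0$ otherwise. By Lemma \ref{groups}(ii), the first case occurs exactly when $K\supset\Gamma_T$. Consequently, the $e_T$-summand of $E[\Gamma_T]_+\wedge U_LZ$ and the $(1-e_T)$-summand of $\widetilde E\wedge U_LZ$ have trivial geometric fixed points. Both summands therefore vanish. So $\pi_k^L(Z)\to\pi_k^L(\widetilde E\wedge U_LZ)$ is the projection to the $e_T$-summand.

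For the last assertion, note that the closed subgroups of $L$ containing $\Gamma_T$ are the groups $H\times\Gamma_T$. Under the stated hypothesis, all geometric fixed points of $\widetilde E\wedge U_LZ$ vanish.
\end{proof}

\subsection{The frame relations}

\begin{prop}\label{relations}
Let $S$ and $T$ be finite sets of indices. Let $G$ and $G'$ be compact Lie groups that avoid $S\cup T$, and put $X=b(G)$ and $Y=b(G')$.

{\rm (i)} If $S\not\subset T$, then $\map(Q_T\otimes X,Q_S\otimes Y)=0$.

{\rm (ii)} If $S\subset T$, then $\ve_*\colon\map(Q_T\otimes X,Q_S\otimes Y)\to\map(Q_T\otimes X,Y)$ is an equivalence.

{\rm (iii)} The map $\ve^*\colon\map(X,Y)\to\map(Q_T\otimes X,Y)$ is an equivalence.
\end{prop}

\begin{proof}
Let $K=H\times\Gamma_T$ with $H\leq G$ closed. By Lemma \ref{groups}(iii) and Proposition \ref{phiQ}, we have $\Phi^KQ_i=0$ for $i\in S\setminus T$, and $\Phi^KQ_i\to\Sph$ is an equivalence for $i\in T$.

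The functor $\Phi^K$ is symmetric monoidal. So in case (i) it annihilates $Q_S\otimes Y$, and in case (ii) it annihilates the cone of $Q_S\otimes Y\to Y$. Both statements follow from Lemma \ref{corep}.

For (iii), take $\U_G=(\U_L)^{\Gamma_T}$ as a complete $G$-universe. Recall that $B_{G'}(\U_L)=\mathbf L(V,\U_L)/G'$, where $G'$ acts freely. If the orbit of an embedding $\phi$ is fixed by $\Gamma_T$, then $\gamma\phi=\phi\,\alpha(\gamma)$ for a homomorphism $\alpha\colon\Gamma_T\to G'$. Since $G'$ avoids $T$, this homomorphism is trivial. So $\phi$ takes values in $\U_G$, and
$$B_{G'}(\U_L)^{\Gamma_T}=B_{G'}(\U_G).$$
By (G4) and Lemma \ref{corep}, the map in (iii) is therefore given on homotopy groups by the composite \eqref{inflation}, for $\Gamma=\Gamma_T$ and $A=B_{G'}(\U_L)_+$. That composite is an isomorphism.
\end{proof}

\section{Proof of the main theorem}\label{final}

\subsection{Compact global spectra are self-similar}

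Let $\F$, $\D$ and $\G$ be as in Theorem \ref{general}. By (G5), we may identify $\G^\omega$ with the thick subcategory of $\Sp^{\gl}\otimes\D$ generated by the objects $b(G)\otimes d$, for $G\in\F$ and $d\in\D^\omega$.

\begin{prop}\label{globalsim}
The stable $\infty$-category $\G^\omega$ is countable and self-similar.
\end{prop}

\begin{proof}
The smash product of two spectra with countable homotopy groups has countable homotopy groups. So countability follows from Subsection \ref{global} and \eqref{kunneth}.

Let $G_1,G_2,\dots$ represent the isomorphism classes in $\F$. Let $\A^n$ be the thick subcategory generated by the objects $b(G_j)\otimes d$ with $j\leq n$ and $d\in\D^\omega$. These subcategories exhaust $\G^\omega$. Let $N^n$ be the set of all $i\geq3$ such that $\Gamma_i$ is involved in none of $G_1,\dots,G_n$. These sets decrease, and they are infinite by Lemma \ref{groups}(i).

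Since $\F$ is closed under products with finite groups, the functors $Q_S\otimes-$ preserve $\G^\omega$. For $S,T\in P(N^n)$, the three conclusions of Proposition \ref{relations} hold for all $X,Y\in\A^n$. Indeed, they hold for the generators by \eqref{kunneth}, and in each variable they hold on a thick subcategory.

Take $S=T$ in (ii) and combine this with (iii). It follows that $Q_S\otimes-$ is fully faithful on $\A^n$. Its essential image $\A^n_S$ is thick, because $\A^n$ is idempotent complete. Put $X_S=Q_S\otimes X$, with the morphism $\ve\otimes1\colon X_S\to X$. Then (F1), (F2) and (F3) follow from (i), (ii) and (iii), respectively, and (F4) holds by construction.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}]
Part (i) of Theorem \ref{general} follows from Proposition \ref{globalsim} and Theorem \ref{reduction}.

Let $\Psi\colon\Ho(\G)\to\Ho(\C)$ be as in part (ii). Then $\Ho(\C)$ has small coproducts, and $\Psi$ restricts to an equivalence $\Ho(\G^\omega)\to\Ho(\C^\omega)$. An object of $\Ho(\C)$ that receives only zero morphisms from compact objects is zero, because this is true in $\Ho(\G)$. Hence $\C\simeq\Ind(\C^\omega)$. By (i), the restriction of $\Psi$ is induced by an equivalence $F\colon\G^\omega\to\C^\omega$, and $\Ind(F)$ is the required equivalence.

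Theorem \ref{main} is the case in which $\D=\Sp$ and $\F$ is the family of all compact Lie groups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{models}]
By Theorem \ref{main}, the underlying $\infty$-category of $\mathscr M$ is equivalent to $\Sp^{\gl}$. In particular, $\Ho(\mathscr M)$ has a set of compact generators.

The global model structure is topological, proper and cofibrantly generated \cite[Section 4.3]{Sch18}. By \cite[Theorem 3.3.3]{SS}, both model categories are therefore connected by Quillen equivalences to combinatorial ones. Two combinatorial model categories with equivalent underlying $\infty$-categories are connected by a zigzag of Quillen equivalences; see \cite{Dug} and \cite[A.3.7]{HTT}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonalg}]
In both cases $\D$ is the category of modules over a ring spectrum $A$, namely $K(n)$ or $L_n\Sph$. The homotopy groups of $A$ are countable. For $L_n\Sph$, this holds because it is a retract of a finite stage of its $E(n)$-based Adams tower \cite[Chapter 8]{Rav}.

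Suppose that $\Ho(\Sp^{\F}\otimes\D)$ is equivalent to the homotopy category of a pretriangulated dg category. By Theorem \ref{general}(ii), all mapping spectra of $\Sp^{\F}\otimes\D$ are then $H\mathbb Z$-modules. By \eqref{kunneth}, one of them is $\map(\Sph\otimes A,\Sph\otimes A)\simeq A$. But $K(n)$ annihilates every $H\mathbb Z$-module, while $K(n)\otimes A\neq0$.
\end{proof}

\end{document}
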